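\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\prob}{\mathbb P}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Uc}{\mathcal U}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Cc}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\core}{\operatorname{Core}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{\bf Definition}

\begin{document}

\title[The critical window of random spherical harmonics]{The critical window of random spherical harmonics: a strict Harris inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound from below the width of the critical window for the excursion sets of random spherical harmonics and of the random plane wave. In degree $\ell$, macroscopic connections do not change as the level ranges over $[-\ell^{-1+c},\ell^{-1+c}]$. In the plane, the correlation length at level $t$ is at least $t^{-1-c}$. This is the strict Harris inequality $\nu>1$, for fields that have neither positive association nor finite energy, and for which no box-crossing estimate is known.

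The proof rests on a new bound for percolation on arbitrary graphs: on a graph with $n$ edges, the event that two given vertices are connected has total influence $O(n^{1/2-c})$. In particular, connection events with small influences are always noise sensitive.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The critical window for random spherical harmonics}
Let $T_\ell$ be the \emph{random spherical harmonic} of degree $\ell$: the centred Gaussian field on the unit sphere $\Sc^2$ with covariance $P_\ell(\langle x,y\rangle)$, where $P_\ell$ is the Legendre polynomial. For $t\in\R$ write $\Uc(t)=\{T_\ell\le t\}$.

Muirhead and Wigman \cite{MW} proved that, with high probability as $\ell\to\infty$, the set $\Uc(t)$ has a unique giant component if $t>0$ is fixed, and has no macroscopic component if $t<0$ is fixed. They single out the behaviour at $t=0$ as a fundamental open problem. According to Bogomolny and Schmit \cite{BS02,BS07} it should be that of critical Bernoulli percolation, in which case the transition takes place in a window of levels of width $\ell^{-3/4+o(1)}$. We consider the following question.

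\smallskip
\emph{How far can the level move from zero before macroscopic connections change?}
\smallskip

The only earlier answer we know of is that nothing changes while the level stays $o(\ell^{-2})$, because there is then typically no critical value to cross (compare \cite{NS09}). We go beyond $\ell^{-1}$, a range that contains more than $\ell$ critical values. Write $A^r$ for the open $r$-neighbourhood of a set $A$.

\begin{theorem}[Critical window for random spherical harmonics]\label{t:sphere}
There exists $c>0$ such that the following holds for all sufficiently large $\ell$. Let $D$ be a closed subset of a spherical cap of radius $1$, let $A_1,A_2\subseteq D$, and put $t=\ell^{-1+c}$. Outside an event of probability at most $\ell^{-c}$, if $\Uc(t)\cap D$ contains a path from $A_1$ to $A_2$, then $\Uc(-t)\cap D^{1/\ell}$ contains a path from $A_1^{1/\ell}$ to $A_2^{1/\ell}$.
\end{theorem}

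The sets $D,A_1,A_2$ need no regularity and may depend on $\ell$. By monotonicity, the theorem also shows that these connections survive every perturbation of $T_\ell$ of uniform norm at most $\ell^{-1+c}$, even one chosen after seeing $T_\ell$.

\begin{corollary}\label{c:sphere}
Let $Q$ be the image of $[-\frac12,\frac12]\times[-\frac14,\frac14]$ under the exponential map at a point of $\Sc^2$. Uniformly over $|t|\le\ell^{-1+c}$, the set $\Uc(t)$ crosses $Q$ in the long direction with probability at most $\frac12+o(1)$, and in the short direction with probability at least $\frac12-o(1)$.
\end{corollary}

Thus neither the supercritical nor the subcritical picture of \cite{MW} has set in at the levels $\pm\ell^{-1+c}$.

\subsection{The correlation length of the random plane wave}
The local limit of $T_\ell$ is the \emph{random plane wave} $h$, the centred Gaussian field on $\R^2$ with covariance $J_0(|x-y|)$. For $t>0$ define its \emph{correlation length}
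\[
\xi(t)=\inf\big\{R\ge1:\ \prob\big(\{h\le t\}\text{ crosses }[0,2R]\times[0,R]\text{ from left to right}\big)\ge\tfrac34\big\}.
\]
It is finite by the theorem of Muirhead, Rivera and Vanneuville \cite{MRV}. The prediction is that $\xi(t)=t^{-\nu+o(1)}$ with $\nu=4/3$.

\begin{theorem}[Strict Harris inequality]\label{t:plane}
There exists $c>0$ such that $\xi(t)\ge t^{-1-c}$ for all sufficiently small $t>0$. In particular $\nu>1$ if the exponent $\nu$ exists.
\end{theorem}

\subsection{Connection events on arbitrary graphs}
Consider Bernoulli bond percolation with parameter $p$ on a finite multigraph. The \emph{influence} $I_e$ of an edge $e$ on an event is the probability that changing the state of $e$ changes the outcome. For an increasing event on $n$ edges one has $\sum_eI_e\le C_p\sqrt n$, and majority shows that this is sharp. For connection events the bound goes back to Moore and Shannon \cite{MS}; see \cite{DZ} for networks with large total influence. We show that no graph attains it.

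\begin{theorem}[Influences of connection events]\label{t:graph}
There exists $c>0$, and for each $p\in(0,1)$ a constant $C_p$, with the following property. On every finite multigraph, the influences on the event that two given vertices are connected satisfy
\[
\sum_{e\in F}I_e\le C_p|F|^{1/2-c}\quad\text{for every set $F$ of edges},\qquad\text{and}\qquad\sum_eI_e^2\le C_p\big(\max_eI_e\big)^c .
\]
\end{theorem}

By the theorem of Benjamini, Kalai and Schramm \cite{BKS} (see \cite{KK} for $p\ne\frac12$), a sequence of events with $\sum_e I_e^2\to0$ is noise sensitive. So a sequence of connection events, on any graphs whatever, is noise sensitive as soon as $\max_eI_e\to0$.

\subsection{Discussion}

\subsubsection{The Harris inequality}
Harris \cite{Ha} argued that in dimension $d$ short-range disorder is irrelevant at a critical point when $\nu>2/d$. Bogomolny and Schmit \cite{BS07} use an extension of this criterion, together with the value of $\nu$ for Bernoulli percolation, to support their conjecture. Theorem \ref{t:plane} establishes the inequality for the random plane wave itself, with no assumption about its universality class.

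For independent models the weak inequality $\nu\ge2/d$ is due to Chayes, Chayes, Fisher and Spencer \cite{CCFS}. The reason is that moving the parameter by $o(R^{-d/2})$ cannot be detected in a box of side $R$. The Cameron--Martin theorem gives the analogue for Gaussian fields with enough spectral mass near the origin \cite{MV,MSe}. On planar lattices strictness follows from box-crossing estimates \cite{Ke}. Neither argument applies here. A change of level of any size can be detected, since it destroys the equation $\Delta h=-h$, and every admissible shift of the field changes sign on the wavelength scale. Even $\nu\ge1$ appears to be new for $h$.

\subsubsection{What remains open}
We do not prove that the nodal domains of $h$ are bounded, nor a box-crossing estimate at level zero, nor a polynomial upper bound on $\xi$. Our exponent $c$ is effective but extremely small.

\subsubsection{Origins of the method}
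Nazarov and Sodin \cite{NS20} used a small independent perturbation of $T_\ell$ to obtain a planar graph of saddles with nearly independent values. We iterate this idea over a polynomial range of amplitudes.

Lemma \ref{l:contact} is a variant of the martingale argument of Aizenman, Kesten and Newman \cite{AKN}, and its consequence \eqref{e:first} is a finite-graph form of Hutchcroft's two-ghost inequality \cite{Hu}. Contacts between clusters were also studied in \cite{Pe}, and the summability of the cluster size distribution was exploited in \cite{Ne}. Iterating a gain obtained by freezing most of the variables is the method of random restrictions from circuit complexity \cite{Su,Has}.

\subsection{Overview of the remainder of the paper}
Section \ref{s:prelim} contains Gaussian preliminaries and an outline of the proof. Section \ref{s:net} concerns graphs only and proves Theorem \ref{t:graph}. Section \ref{s:reduce} reduces the excursion sets to a sequence of graphs, and Section \ref{s:main} proves the remaining results.

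\section{Preliminaries and outline of the proof}\label{s:prelim}

\subsection{Preliminaries}
We treat the sphere and the plane together. Either $f=h$ and $R$ is a large number, or $f$ is $T_\ell$ transported to the sphere of radius $R=\sqrt{\ell(\ell+1)}$. In both cases $f$ has unit variance and $\Delta f=-f$. Fix a geodesic ball $\Omega$ of radius $R$. We prove the following statement.

\begin{theorem}\label{t:main}
There exists $c>0$ such that, for large $R$, closed $D\subseteq\Omega$ and $A_1,A_2\subseteq D$, the following holds with probability at least $1-R^{-c}$. If $\{f\le R^{-1+c}\}\cap D$ contains a path from $A_1$ to $A_2$, then $\{f\le-R^{-1+c}\}\cap D^1$ contains a path from $A_1^1$ to $A_2^1$.
\end{theorem}

All points considered lie in $\Omega^2$, and $C^k$ norms are taken over $\Omega^3$. The constants $c,C$ are absolute and may change from line to line. Put $M=\log R$, and let $\kappa$ be the covariance of $f$. We use three standard facts, which follow from Hilb's asymptotics \cite[Theorem 8.21.6]{Sz}, elliptic regularity and the Borell--TIS inequality.
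\begin{enumerate}[(F1)]
\item On $\Omega^3$, the function $\kappa(x,y)$ and each of its derivatives is $O((1+d(x,y))^{-1/2})$.
\item In normal coordinates on a ball of fixed radius, $\kappa(x,y)-J_0(|x-y|)$ and each of its derivatives is $O(1/R)$.
\item $\prob(\|f\|_{C^3}>M)=O(R^{-100})$.
\end{enumerate}
We call $(f(x),\nabla f(x))$ the \emph{jet} at $x$.

\begin{lemma}[Non-degeneracy]\label{l:nondeg}
There exists $A\ge6$ such that, for large $R$:
\begin{enumerate}[i.]
\item The jet and the trace-free part of $\nabla^2f$ at a point have a bounded joint density on $\R^5$.
\item If $d=\min\{d(x,y),1\}>0$, then the jets at $x,y$ have joint density at most $Cd^{-5}$, and $1-|\kappa(x,y)|\ge cd^2$.
\item If $R^{-1/(2A)}\le d\le1$, then the jets at three points at mutual distance at least $d$ have covariance matrix at least $cd^AI$.
\end{enumerate}
\end{lemma}

\begin{proof}
The spectral measure of $h$ is uniform on the unit circle, so derivatives of $h$ at a point are non-degenerate if their symbols are linearly independent on the circle. With (F2) this gives (i).

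The jets of $h$ at distinct points are non-degenerate. Otherwise a non-zero distribution $\phi$ of order at most one, supported on these points, would have Fourier transform vanishing on the circle. Then $\phi=(\Delta+1)\phi_1$ with $\phi_1$ compactly supported. By analyticity $\phi_1$ is supported on the same points, so $\phi$ has order at least two, a contradiction.

If $d(x,y)\ge1$, let $Z$ be the pair of jets at $x,y$. Otherwise take normal coordinates with $x=0$, $y=(d,0)$, and put
\[
Z=\Big(f(0),\ \nabla f(0),\ \frac{\nabla f(y)-\nabla f(0)}d,\ \frac{f(y)-f(0)-\frac d2(\partial_1f(0)+\partial_1f(y))}{d^3}\Big).
\]
The entries are averages over $[0,y]$ of derivatives of order at most three. As $d\to0$ they tend to $(f,\nabla f,\partial_1\nabla f,-\frac1{12}\partial_1^3f)(0)$, whose symbols are linearly independent on the circle. By compactness, (F1) and (F2), the covariance of $Z$ is at least $cI$ uniformly in $x\ne y$. The linear map from the jets to $Z$ has determinant $\pm d^{-5}$ and norm $O(d^{-3})$. This gives the density bound in (ii). The bound on $\kappa$ follows from non-degeneracy and, for small $d$, from Taylor's formula.

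For (iii), let $C_1$ be a large constant. If one point is at distance at least $C_1$ from the other two, its jet is almost uncorrelated with their vector $Z$ by (F1), and the covariance is at least $cd^6I$. Otherwise the three points have diameter at most $2C_1$. For $h$, the determinant of the covariance is an analytic function of the points which vanishes only when two coincide. By \L ojasiewicz's inequality it is at least $cd^A$ for some $A$, and hence so is the least eigenvalue. This transfers to the sphere by (F2), since $d^A\ge R^{-1/2}$.
\end{proof}

\begin{lemma}[Pairs and triples of critical points]\label{l:KR}
Let $u=af$ with $a\in[\frac12,1]$, and let $\zeta,d\in(0,1]$ and $L\ge1$. Count critical points of $u$ with $|u|\le\zeta$, on the event $\|u\|_{C^3}\le2M$.
\begin{enumerate}[i.]
\item The expected number of pairs whose distance lies in $[\zeta,d]$ is at most $CM^4R^2\zeta^2d$.
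\item If $d\ge R^{-1/(2A)}$, the expected number of triples whose mutual distances lie in $[d,L]$ is at most $CM^6R^2L^4\zeta^3d^{-5A}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a pair at distance $r\in[\zeta,d]$. At either point, the Hessian applied to the unit vector towards the other is $O(Mr)$. Its trace is $-u=O(r)$, so the whole Hessian is $O(Mr)$. By the Kac--Rice formula \cite{AW} and Lemma \ref{l:nondeg}(ii), the expected number of pairs is at most $CR^2\int_0^d\zeta^2r^{-5}(Mr)^4\,r\,dr$. For (ii), use Lemma \ref{l:nondeg}(iii) and bound each Hessian determinant by $CM^2$.
\end{proof}

\subsection{Outline of the proof}
Suppose that $f$ is known up to an error $\eta$. Then only about $R^2\eta$ saddles have an undetermined sign, and they form the edges of a planar graph. Most of them are irrelevant to a given connection, because they lead to dead ends or are short-circuited. We call the rest the \emph{core}. We aim to show that the core has only $O(1)$ edges when $\eta=R^{-1+c}$. There are three steps.

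\begin{enumerate}[1.]
\item \textbf{Shrinkage.} On any graph with independent edge values, dividing the uncertainty by $1/\eps$ shrinks the core by a factor $\eps^{2+c}$. The Aizenman--Kesten--Newman argument suggests the factor $\eps^2$. We gain because clusters cannot carry a positive fraction of the edges at every size, and we iterate the gain.
\item \textbf{Reduction to graphs.} We write $f$ as a sum of boundedly many independent copies with decreasing amplitudes, and reveal them in turn. At each stage a connecting path can be rerouted through the current core. The equation $\Delta f=-f$ makes degenerate saddles rare enough to be treated as boundary conditions.
\item \textbf{Local independence.} The saddle values are not independent, since $f$ has only about $R$ degrees of freedom in $\Omega$. But planar separators cut the graph into small pieces, and within a piece the next copy of $f$ has an independent component at almost every edge. Since only expectations are involved, dependence between pieces is harmless.
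\end{enumerate}

\section{Cores of networks}\label{s:net}

\subsection{Definition and basic properties}
A \emph{network} is a finite multigraph $G$ with a set of \emph{terminal} vertices and real edge weights $(X_e)$. Throughout this section, $n$ is the number of edges and $b$ the number of terminals.

\begin{definition}
At \emph{width} $\eps>0$, an edge is \emph{open} if $X_e<-\eps$, \emph{closed} if $X_e>\eps$, and \emph{undecided} otherwise. The \emph{$\eps$-minor} is obtained by contracting the open edges and deleting the closed ones; its terminals are the vertices that contain a terminal. The \emph{core} $\core_\eps(G)$ is the set of undecided edges lying on a self-avoiding path of the $\eps$-minor between two distinct terminals.
\end{definition}

Equivalently, an undecided edge $e$ is in the core if it has a \emph{witness}. This is a walk in $G$ between terminals which avoids closed edges and uses $e$ once, such that no open path (even of length zero) joins the part before $e$ to the part after $e$. We need two properties.

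\begin{enumerate}[(C1)]
\item Let $\eps<\delta$, and let $G_\delta$ be the network formed by $\core_\delta(G)$ in the $\delta$-minor. Then $\core_\eps(G)\subseteq\core_\eps(G_\delta)$.
\item Let $G'$ be a subgraph of $G$, whose terminals include those of its vertices that are terminals of $G$ or are incident to an edge outside $G'$. Then every edge of $G'$ in $\core_\eps(G)$ is in $\core_\eps(G')$.
\end{enumerate}
For (C1), lift a self-avoiding path between terminals of the $\eps$-minor to one of the $\delta$-minor. All edges of the lift lie in $\core_\delta(G)$, so it is a witness in $G_\delta$. For (C2), take the maximal stretch of a witness that contains $e$ and stays in $G'$.

Call random weights \emph{admissible} if they are independent and each has a density on $[-1,1]$ whose values differ by at most a factor $2$. The densities then lie in $[\frac14,1]$.

\begin{theorem}[Shrinkage]\label{t:shrink}
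There exist $c_1\in(0,1]$ and $C$ such that every network with admissible weights satisfies
\[
\E|\core_\eps(G)|\le C(\eps^{2+c_1}n+b),\qquad0<\eps\le1 .
\]
\end{theorem}

This follows by iterating a single step.

\begin{proposition}\label{p:step}
There exist $\eps_0>0$ and $C_0$ with the following property. For every network with admissible weights and $n\ge C_0b$, there is a non-random $\eps\in[\eps_0,\frac12]$ such that $\E|\core_\eps(G)|\le\frac12\eps^2n$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:shrink} assuming Proposition \ref{p:step}]
Choose $c_1\in(0,1]$ with $\eps_0^{c_1}\ge\frac12$. We show by induction on $\lceil\log_2(1/\eps)\rceil$ that
\[
\E|\core_\eps(G)|\le\eps_0^{-3}\eps^{2+c_1}n+C_0b .
\]
This is trivial if $\eps\ge\eps_0$ or $n<C_0b$. Otherwise let $\delta$ be the width given by the proposition, and condition on the status of every edge at width $\delta$. The weights $X_e/\delta$ on $G_\delta$ are admissible, and $G_\delta$ has at most $b$ terminals. By (C1) and the induction hypothesis,
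\[
\E|\core_\eps(G)|\le\eps_0^{-3}(\eps/\delta)^{2+c_1}\cdot\tfrac12\delta^2n+C_0b .
\]
Since $\frac12\delta^{-c_1}\le1$, this completes the induction.
\end{proof}

\subsection{Contacts between clusters}
Let the weights be admissible, and let $\omega_t=\{e:X_e\le t\}$. For $|t|\le\frac12$ this is an independent percolation with parameters $p_e\in[\frac18,\frac78]$. The \emph{size} $|K|$ of a cluster $K$ is the sum of the degrees in $G$ of its vertices. Sizes add up to $2n$, and at most $|K|$ edges are incident to $K$.

Let $\Gamma$ be a set of vertices. If $K$ is disjoint from $\Gamma$, let $d_\Gamma(K)$ be the number of edges joining $K$ to other clusters that either meet $\Gamma$ or have size at least $|K|$. Let $\Cc_m(\Gamma)$ be the family of clusters that are disjoint from $\Gamma$ and have size in $[m,2m)$. Put $\psi(a)=a\log(e/a)$ for $a\le1$ and $\psi(a)=1$ for $a\ge1$. This function is non-decreasing, concave and subadditive.

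\begin{lemma}[Few contacts]\label{l:contact}
For $|t|\le\frac12$, $m\ge1$ and non-random $\Gamma$, the clusters of $\omega_t$ satisfy
\[
\E\sum_{K\in\Cc_m(\Gamma)}d_\Gamma(K)^2\le Cn\,\psi\Big(\frac1{2n}\E\sum_{K\in\Cc_m(\Gamma)}|K|\Big).
\]
\end{lemma}

\begin{proof}
Let $K_x$ be the cluster of a vertex $x$. Fix a vertex set $\Gamma'$, and let $W$ be the union of the clusters meeting $\Gamma'$. On $\{x\notin W\}$, let $d'$ be the number of edges between $K_x$ and $W$.

Let $\Xi$ be the sum of $\mathbf 1_{e\in\omega_t}-p_e$ over the edges incident to $K_x$. Let $\Xi'$ be the same sum with the edges incident to $W$ omitted. The omitted edges are not in $\omega_t$, so $\Xi'-\Xi\ge d'/8$.

If we explore $K_x$ one edge at a time, $\Xi$ is the final value of a martingale with increments bounded by $1$. The same is true of $\Xi'$ conditionally on $W$, because the edges not incident to $W$ keep their law. On $\{|K_x|<2m\}$ both martingales stop within $2m$ steps. Azuma's maximal inequality gives
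\begin{equation}\label{e:azuma}
\prob\big(x\notin W,\ |K_x|<2m,\ d'\ge\lambda\sqrt m\big)\le Ce^{-c\lambda^2},\qquad\lambda>0 .
\end{equation}

Now form $\Gamma'$ by adding each vertex $v$ to $\Gamma$ independently with probability $1-e^{-\deg(v)/m}$. Condition on a configuration $\omega_t$ with $K_x\in\Cc_m(\Gamma)$. Then $K_x$ misses $\Gamma'$ with probability at least $e^{-2}$. Independently of this, each edge counted by $d_\Gamma(K_x)$ leads to $W$ with probability at least $\frac12$, so at least a quarter of them do with probability at least $\frac13$.

Hence \eqref{e:azuma} shows that $Y_x=m^{-1}d_\Gamma(K_x)^2\mathbf 1_{K_x\in\Cc_m(\Gamma)}$ satisfies $\prob(Y_x\ge y)\le Ce^{-cy}$. Integrating the tail,
\[
\E Y_x\le C\psi\big(\prob(K_x\in\Cc_m(\Gamma))\big).
\]
The sum in the lemma is at most $\sum_x\deg(x)Y_x$, and we conclude by Jensen's inequality.
\end{proof}

There are at most $2n/m$ clusters of size at least $m$. So the Cauchy--Schwarz inequality gives
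\begin{equation}\label{e:first}
\E\sum_{K\in\Cc_m(\emptyset)}d_\emptyset(K)\le Cn/\sqrt m .
\end{equation}
In particular, the expected number of edges that join two distinct clusters of size at least $m$ is at most $Cn/\sqrt m$.

\subsection{Proof of Proposition \ref{p:step}}
Below, $m$ ranges over powers of $2$. Fix a small $\delta>0$, and then $H\ge1$ such that $\sum_{m\ge H\eps^{-2}}\psi(e^{-\delta^2\eps^2m})\le\delta$ for all $\eps>0$. Next fix $k_0$ large in terms of $\delta$ and $H$, and $k_1$ with $\sum_{k=k_0}^{k_1}\delta/k>1$. The constants $C$ in this proof do not depend on these choices.

Let $C_0=2^{11^{k_1+1}}$, and attach $C_0$ loops with uniform weights to each terminal. This does not change the core, and it at most doubles $n$. We continue to write $n$ for the number of edges.

\smallskip
\textbf{Choice of the width.} Put
\[
a_m(t)=\frac1{2n}\sum_x\deg(x)\,\prob\big(m\le|K_x|<2m\text{ in }\omega_t\big).
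\]
Since $\sum_ma_m(0)\le1$, there is $k\in[k_0,k_1]$ such that, with $m_0=2^{11^k}$,
\[
\bar a:=\sum_{m_0\le m<m_0^{11}}a_m(0)\le\delta/k .
\]
Set $\eps=m_0^{-5}$ and $q=\delta^2\eps^2$. As $k_0$ is large, $H\eps^{-2}\le m_0^{11}$, and every terminal has degree at least $\max\{m_0^3,1/q\}$. We claim that
\begin{equation}\label{e:smallmass}
\sum_{m\ge m_0}\psi\big(e^{-qm}a_m(t)\big)\le C\delta\qquad\text{for }|t|\le\eps .
\end{equation}

The terms with $m\ge H\eps^{-2}$ contribute at most $\delta$. For smaller $m$, note that the event $m\le|K_x|<2m$ is decided by revealing at most $2m$ edges. The likelihood ratio between $\omega_t$ and $\omega_0$ along this exploration has second moment at most $(1+C\eps^2)^{2m}$. By the Cauchy--Schwarz and Jensen inequalities,
\[
a_m(t)\le a_m(0)+C_H\,\eps\sqrt{m\bar a},
\]
where $C_H$ depends only on $H$. The second terms form a geometric sequence bounded by $C_H\sqrt{H/k_0}$, so they contribute at most $\delta$ to \eqref{e:smallmass} if $k_0$ is large. By concavity, the first terms contribute at most $\bar a\log(11^{k+1}e/\bar a)\le C\delta$. This proves \eqref{e:smallmass}.

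\smallskip
Let $\Gamma$ consist of the terminals, together with each vertex $v$ independently with probability $1-e^{-q\deg(v)}$. A cluster $K$ meets $\Gamma$ with probability at most $q|K|$, and misses it with probability at most $e^{-q|K|}$.

A core edge joins two distinct clusters of $\omega_{-\eps}$. We divide the core edges into three types according to these clusters. Note that, given $\omega_{-\eps}$, the edges outside it are undecided independently, each with probability at most $C\eps$.

\smallskip
\textbf{Type 1: both clusters meet $\Gamma$.} Charge the edge to the smaller cluster. By \eqref{e:first}, the expected number of these edges is at most
\[
C\eps\sum_m\min\{1,qm\}\,\frac n{\sqrt m}\le C\eps\sqrt q\,n=C\delta\eps^2n .
\]

\smallskip
\textbf{Type 2: one cluster $K$ has size less than $m_0$.} Then $K$ contains no terminal. So the path through our edge $e$ in the minor has a second undecided edge $e'$ at $K$. The edges $e,e'$ lead from $K$ to distinct clusters $K_1,K_2$.

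If $K_1$ or $K_2$ has size less than $m_0^3$, the path continues from it along a third undecided edge. Given $\omega_{-\eps}$ there are at most $Cnm_0^4$ possible triples of edges. Their expected contribution is at most $Cnm_0^4\eps^3=C\eps^2n/m_0$.

Otherwise the contribution is at most $C\eps^2\E N$, where $N$ is the number of pairs $(e,e')$ that join a cluster of $\omega_{-\eps}$ of size less than $m_0$ to two distinct clusters of size at least $m_0^3$. Given such a pair, add $e'$ to $\omega_{-\eps}$. This changes the probability of the configuration by a bounded factor. Now $e$ joins two distinct clusters of size at least $m_0^3$, and $e'$ is a bridge of one of them whose removal leaves an endpoint $x$ of $e$ in a part of size less than $m_0$.

For given $x$ there are at most $m_0$ such bridges. Indeed, the corresponding parts are nested, since otherwise two of them would cover the cluster of $x$; so all the bridges are incident to the largest part. By \eqref{e:first}, $\E N\le Cm_0\cdot nm_0^{-3/2}$. Altogether, Type 2 contributes at most $C\eps^2n/\sqrt{m_0}$.

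\smallskip
\textbf{Type 3: all other core edges.} Let $e$ be such an edge, with endpoints $x,y$. Say that $x,y$ are \emph{linked} in a configuration if they are connected to each other, or are both connected to $\Gamma$. They are not linked in $\omega_{-\eps}\setminus\{e\}$, where both their clusters have size at least $m_0$. They are linked in $\omega_\eps\setminus\{e\}$, because $e$ has a witness. So they become linked through some edge $e'\neq e$, at the level $t=X_{e'}\in[-\eps,\eps]$.

Let $B_{e,e'}(t)$ be the event that, in $\omega_t\setminus\{e,e'\}$, the clusters of $x,y$ have size at least $m_0$, the vertices $x,y$ are not linked, and adding $e'$ links them. This event is independent of $X_e$ and $X_{e'}$. The expected number of edges of Type 3 is therefore at most
\[
2\eps\sum_{e\ne e'}\int_{-\eps}^\eps\prob(B_{e,e'}(t))\,dt\le C\eps^2\sup_{|t|\le\eps}\sum_{e\neq e'}\prob\big(B_{e,e'}(t),\ e,e'\notin\omega_t\big).
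\]
On the last event, at least one of the clusters of $x,y$ misses $\Gamma$. Call it $K$, choosing the smaller one if both do. Then both $e$ and $e'$ are counted by $d_\Gamma(K)$. So the last sum is at most $\sum_{m\ge m_0}\E\sum_{K\in\Cc_m(\Gamma)}d_\Gamma(K)^2$. Apply Lemma \ref{l:contact}, average over $\Gamma$ by Jensen's inequality, and use \eqref{e:smallmass}. This bounds the sum by $C\delta n$.

\smallskip
Adding the three types gives $\E|\core_\eps(G)|\le C(\delta+m_0^{-1/2})\eps^2n$. If $\delta$ is small and $k_0$ is large, this is at most $\frac14\eps^2n$, which suffices in view of the added loops. Finally $\eps\ge\eps_0:=2^{-5\cdot11^{k_1}}$. \qed

\subsection{Proof of Theorem \ref{t:graph}}
Let the two given vertices be the terminals, and let $\bar p=\min\{p,1-p\}$. Put $X_e=(U_e-p)/\bar p$ with $U_e$ independent and uniform on $[0,1]$, so that $\{e:X_e\le0\}$ is Bernoulli percolation.

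Condition on the signs of the weights outside $F$, and on the status at width $1$ of the edges of $F$. Contract or delete the edges whose signs are now known. What remains is a network with at most $|F|$ edges and admissible weights. An edge of it that is pivotal and has $|X_e|\le\eps$ lies in $\core_\eps$. Pivotality of $e$ is independent of $X_e$, so Theorem \ref{t:shrink} gives
\[
2\bar p\,\eps\sum_{e\in F}I_e\le C(\eps^{2+c_1}|F|+2).
\]
The choice $\eps=|F|^{-1/(2+c_1)}$ proves the first bound, with $c=\frac12-\frac1{2+c_1}$. It follows that the $j$th largest influence is at most $C_pj^{-1/2-c}$. As $(\frac12+c)(2-c)>1$, we get $\sum_eI_e^{2-c}\le C_p$, and the second bound follows. \qed

\subsection{Gaussian weights with twins}
Nearby saddles receive almost the same noise, so we need a version of Theorem \ref{t:shrink} in which some pairs of edges share a variable. Put $c_0=c_1/2$.

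\begin{corollary}\label{c:twins}
Partition the edges into classes of one or two edges, and call the latter \emph{twins}. Let $X_e=\mu_e+Z_{[e]}$, where the $Z_{[e]}$ are independent standard Gaussians indexed by the classes, and $|\mu_e|\le\Lambda$ for some $\Lambda\ge1$. Let $\Pi(\delta)$ be the number of twins both of whose weights lie in $[-\delta,\delta]$. Then, for $0<\eps\le1$,
\[
\E|\core_\eps(G)|\le C\Big((\Lambda\eps)^{2+c_0}n+b+\sum_{1\le2^j\le1/\eps}4^{-j}\,\E\Pi(3\cdot2^j\eps)\Big).
\]
\end{corollary}

\begin{proof}
Let $\delta\le1/(4\Lambda)$, and call a twin $\{e,e'\}$ \emph{tight} if $|\mu_e-\mu_{e'}|\le2\delta$. Condition on the weights of the tight twins and on the status at width $\delta$ of all other edges. This determines $G_\delta$.

At most $2\Pi(3\delta)$ edges of $G_\delta$ belong to tight twins. Remove them and make their endpoints terminals. If any other edge of $G_\delta$ has a partner, the partner's status is forced by the fact that the edge is undecided. So the remaining weights are independent Gaussians conditioned to lie in $[-\delta,\delta]$, and after division by $\delta$ they are admissible. By (C1), (C2) and Theorem \ref{t:shrink}, for $\tau<1$,
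\[
\E|\core_{\tau\delta}(G)|\le C\big(\tau^{2+c_1}\E|\core_\delta(G)|+b+\E\Pi(3\delta)\big).
\]
Fix a negative power $\tau$ of $2$ with $C\tau^{c_0}\le1$. Iterate over the widths $\delta=\tau^{-i}\eps\le1/(4\Lambda)$ with $i\ge1$, and use the trivial bound $n$ at the largest width. If there is no such width, the trivial bound already suffices.
\end{proof}

\section{From excursion sets to networks}\label{s:reduce}

\subsection{The scales}
With $A$ as in Lemma \ref{l:nondeg}, put
\[
\theta=\frac{c_0}{100},\qquad\gamma=\frac\theta{15A+110},\qquad\eps=R^{-\gamma},\qquad s=\eps^{c_0/10}.
\]
Define $\eta_k=\eps^{k-J}R^{-1}s^{-1/2}$ for $0\le k\le J$, where $J$ is the largest integer for which $\eta_0\le R^{-\theta}$. Then $J$ does not depend on $R$, and
\begin{equation}\label{e:scales}
\eta_k\le\eps^{15A+110},\qquad\eta_0\ge R^{-2\theta},\qquad s^{J-1}\le R^{-8\theta}.
\end{equation}
Finally put $\eta_{J+1}=s^{1/4}\eta_J=R^{-1}s^{-1/4}$ and $t=\eta_{J+1}/10$.

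Let $g_0,\dots,g_{J+1}$ be independent copies of $f$. Let $\sigma_{k+1}=\eta_k/(20M)$ for $0\le k\le J$, and choose $\sigma_0>0$ so that $\sum_k\sigma_k^2=1$. Put $f_k=\sum_{i\le k}\sigma_ig_i$, and realise $f$ as $f_{J+1}$. Each $f_k$ has the law of $af$ for some $a\in[\frac12,1]$.

Let $\Ec_k$ be the event that $\|g_i\|_{C^3}\le M$ for all $i\le k$. Objects defined from $f_k$ are considered on $\Ec_k$, and are taken to be empty off this event. On $\Ec_{J+1}$,
\begin{equation}\label{e:close}
\|f_k\|_{C^3}\le2M,\qquad\|f_j-f_k\|_{C^3}\le\eta_k/10\quad(j\ge k).
\end{equation}

Fix $k\le J$. We abbreviate
\[
u=f_k,\quad v=f_{k+1},\quad\eta=\eta_k,\quad\eta'=\eta_{k+1},\quad\rho=\rho_k=\eta^{1/3},\quad\beta=\rho^{0.95}.
\]
Note that $M\rho=o(\beta)$, $\eta=o(\beta\rho^2)$, $\eta^2/\beta=o(\eta')$ and $\eta'=o(\eta)$.

\subsection{Almost singular points}
Define
\[
\Sigma=\{|u|\le\eta,\ |\nabla u|\le2\rho^2\},\qquad F=\{x\in\Sigma:\ |\nabla^2u(x)|\le2\beta\},
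\]
using the operator norm. A \emph{regular saddle} is a critical point $S$ of $u$ with $|u(S)|\le2\eta$ and $|\nabla^2u(S)|\ge\beta$. Fix a maximal $\rho$-separated set of points, and call one of them \emph{flat} if it is within distance $\rho$ of $F$.

\begin{lemma}[Local structure]\label{l:local}
For large $R$ the following hold.
\begin{enumerate}[i.]
\item Every point of $\Sigma\setminus F$ is within distance $\rho$ of a regular saddle. Regular saddles are at mutual distance at least $c\beta/M$.
\item A regular saddle $S$ has normal coordinates with the following properties, where $p^\pm=(\pm8\rho,0)$ and diameters refer to the ball $B(S,9\rho)$.
\begin{enumerate}[(a)]
\item $u$ is concave on horizontal lines. Each $z\in B(S,4\rho)$ with $u(z)<-\eta/2$ is joined to $p^+$ or $p^-$ in $\{u<-\eta/2\}\cap B(S,9\rho)$. If $u\ge-\eta/2$ on the vertical diameter, it is joined to the one on its own side.
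\item On $\Ec_{k+1}$ we have $v\le v(S)+\eta'/10$ on the horizontal diameter, and $v\ge v(S)-\eta'/10$ on the vertical diameter.
\end{enumerate}
\item The expected number of flat points is at most $CR^2\beta^5\rho^2$. If $z$ is within distance $50\rho$ of a flat point and $u(z)<-\eta$, then $u<-\eta/2$ on $B(z,c\rho^2/\beta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The trace of $\nabla^2u$ is $-u$. So at a point where $|u|\le2\eta$ and $\lambda=|\nabla^2u|\ge\beta$, we can choose normal coordinates in which
\[
\nabla^2u=\lambda\big(\operatorname{diag}(-1,1)+o(1)\big)
\]
on the ball of radius $100\rho$. Moreover $\nabla u$ is injective on the ball of radius $c\beta/M$.

If the point is in $\Sigma\setminus F$, the inverse function theorem gives a critical point within distance $C\rho^2/\beta=o(\rho)$. The value of $u$ there differs by at most $C\rho^4/\beta=o(\eta)$. This proves (i).

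At a regular saddle, Taylor's formula gives $u<-\eta$ on the segments $\{\pm8\rho\}\times[-4\rho,4\rho]$. By concavity, $u$ is non-increasing along one of the two horizontal rays from $z$, and this ray reaches one of the segments. If $u\ge-\eta/2$ on the vertical diameter, we may take the ray pointing away from it. This proves (a). The function $v$ obeys the same Hessian estimate, and $|\nabla v(S)|\le\eta$. So (b) holds with the error $\eta^2/\beta=o(\eta')$.

Within distance $51\rho$ of a flat point we have $|\nabla^2u|\le3\beta$, $|\nabla u|\le C\beta\rho$ and $|u|\le C\beta\rho^2$. By Lemma \ref{l:nondeg}(i), a given point is flat with probability at most $C\beta^2(\beta\rho)^2\beta\rho^2$, and there are at most $CR^2\rho^{-2}$ points. The last assertion follows from the gradient bound.
\end{proof}

Put $s_0=\eps^3$ and $L=\eps^{-26}$. Call a regular saddle \emph{crowded} if another lies within distance $s_0$, or if, once all such saddles are discarded, two others remain within distance $L$ of it. Let
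\[
B_k=\#\{\text{crowded saddles}\}+(\beta/\rho)^2\,\#\{\text{flat points}\}.
\]
By Lemmas \ref{l:KR} and \ref{l:local}(iii), together with \eqref{e:scales},
\begin{equation}\label{e:bad}
\E B_k\le CM^6R^2\big(\eta^2s_0+\eta^3L^4s_0^{-5A}+\beta^7\big)\le CM^6R^2\eta_k^2\,\eps^3 .
\end{equation}
Here we used $\beta^7\le\eta^{2.2}$.

\begin{lemma}[Pushing down]\label{l:push}
On $\Ec_{J+1}$ there is a continuous map $\Phi_k$ of $\{f\le t\}\cap\Omega^1$ into $\{f\le t\}$ which moves points by at most $2\rho$ and does not increase $u$. For each $x$, either $u(\Phi_kx)<-\eta$, or some point of $\Sigma$ is within distance $2\rho$ of both $x$ and $\Phi_kx$.
\end{lemma}

\begin{proof}
Let $\chi$ be a Lipschitz function with values in $[0,1]$, equal to $0$ where $|\nabla u|\le\rho^2$ and to $1$ where $|\nabla u|\ge2\rho^2$. Let $\Phi_k$ be the flow of $-\chi\nabla u/|\nabla u|^2$ for time $2\eta$. Trajectories have length at most $2\eta/\rho^2=2\rho$. Neither $u$ nor $f$ increases along them, since $|\nabla(f-u)|<\rho^2$.

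Initially $u\le\eta/5$. If finally $u\ge-\eta$, then $|u|\le\eta$ along the whole trajectory and $\chi<1$ somewhere on it. That point belongs to $\Sigma$.
\end{proof}

\subsection{The networks}\label{ss:networks}
Fix $D,A_1,A_2$. Let $r_0=3\rho_0$ and $r_{k+1}=r_k+15\rho_k$, so that $r_{J+1}<1$. We define inductively a set $\Sc_k$ of regular saddles of $f_k$, called \emph{candidates}, which depends only on $g_0,\dots,g_k$. The set $\Sc_0$ consists of all regular saddles of $f_0$.

Given $\Sc_k$, discard the candidates $S$ for which $B(S,4\rho)$ misses $D^{r_k}$. Call a remaining candidate \emph{good} if it is not crowded and is at distance more than $20\rho$ from $F$. Let $Y$ be the union of $F^{3\rho}$ and the balls $B(S,4\rho)$ around the remaining candidates that are not good. The balls $B(S,9\rho)$ around good candidates are disjoint from $Y$ and from each other. Put $r=r_k+13\rho$, and define a network $G_k$ as follows.

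\begin{itemize}
\item The vertices are the components of $\{u<-\eta/2\}\cap D^r$. Each good candidate $S$ is an edge, joining the components of $p^-$ and $p^+$. Its weight is $v(S)$.
\item A vertex is a terminal if it contains a point of $Y\cap D^{r_k}$ at which $u<-\eta$.
\item For $i=1,2$, all vertices meeting $A_i^r$ are identified to a single terminal $a_i$.
\end{itemize}

Isolated vertices that are not terminals are ignored. Before the identifications the graph is planar: the vertices are disjoint connected open sets, and the edges are the disjoint segments $[p^-,p^+]$, which by concavity meet no other vertex. By Lemma \ref{l:local}(ii)(a) and (iii), there are at most $CB_k$ terminals other than $a_1,a_2$. Apart from its weights, $G_k$ depends only on $g_0,\dots,g_k$.

Let $\core_k$ be the core of $G_k$ at width $3\eta'$, and put
\[
Y^*=Y\cup\bigcup_{S\in\core_k}B(S,9\rho).
\]
For $k<J$, let $\Sc_{k+1}$ be the set of regular saddles of $f_{k+1}$ within distance $3\rho$ of $Y^*$. By Lemma \ref{l:local}(i) and \eqref{e:scales}, these saddles are at mutual distance at least $c\eps^{1/3}\beta/M>100\rho$. Therefore
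\begin{equation}\label{e:cand}
|\Sc_{k+1}|\le|\core_k|+B_k .
\end{equation}

A \emph{$k$-route} is a path from $A_1^{r_k}$ to $A_2^{r_k}$ in $\{f\le t\}\cap D^{r_k}$ which is contained in
\[
\{u<-\eta\}\ \cup\ F^{3\rho}\ \cup\bigcup_{S\in\Sc_k}B(S,4\rho).
\]

\begin{lemma}[Rerouting]\label{l:reroute}
On $\Ec_{J+1}$, suppose that there is a $k$-route. Then there is a path from $A_1^r$ to $A_2^r$ in $\{f\le t\}\cap D^r$ which is contained in $\{v\le-2\eta'\}\cup Y^*$. If $k<J$, there is also a $(k+1)$-route.
\end{lemma}

\begin{proof}
The components of $\{u<-\eta/2\}$ lie in $\{v\le-2\eta'\}$, by \eqref{e:close}. So does the segment $[p^-,p^+]$ of an open edge, by Lemma \ref{l:local}(ii)(b). Also $\{v\le-2\eta'\}\subseteq\{f\le t\}$. In particular the first claim is clear if one component meets both $A_1^r$ and $A_2^r$, so assume that $a_1\neq a_2$.

By compactness, cut the route into finitely many arcs, each contained in $\{u<-\eta\}$, in $Y$, or in the ball $B(S,4\rho)$ of a good candidate. Merge consecutive arcs lying in the same one of these sets. An arc of the first kind lies in a vertex, and arcs of the other two kinds are adjacent only to arcs of the first kind.

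If the route begins or ends in the ball of a good candidate, both endpoints of that edge are identified with $a_1$ or with $a_2$, and we drop this arc. For any other arc in such a ball, Lemma \ref{l:local}(ii)(a) attaches each of its ends to $p^-$ or $p^+$. If the ends attach to different points, we say that the route \emph{traverses} $S$. In that case $p^-$ and $p^+$ are joined in $\{f\le t\}\cap B(S,9\rho)$.

A closed edge is not traversed. Indeed, on its vertical diameter $v\ge2\eta'$, and so $f>t$ and $u\ge-\eta/2$ there. The arc therefore stays on one side of the diameter, and both its ends attach to the same point.

The route thus gives a sequence of walks in $G_k$ between terminals, which avoid closed edges and are separated by arcs in $Y$. Project each walk to the minor and erase its loops. The remaining edges are traversed edges of $\core_k$. Using open edges, lift the result to a walk in $G_k$ with the original endpoints.

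Concatenate the new walks with the arcs in $Y$. Keep only the part after the last visit to $a_1$, if there is one, and before the next visit to $a_2$, if there is one. This part makes no use of the identifications. So it is realised by a path made of paths within vertices, segments of open edges, crossings of the balls $B(S,9\rho)$ with $S\in\core_k$, and arcs in $Y$. This proves the first claim.

If $k<J$, apply $\Phi_{k+1}$ to this path. Points of $\{v\le-2\eta'\}$ remain in that set. Consider a point of $Y^*$ whose image is not in $\{v<-\eta'\}$. By Lemmas \ref{l:push} and \ref{l:local}(i) at stage $k+1$, either its image is in $F^{3\rho_{k+1}}$, where $F$ now refers to $f_{k+1}$, or both the point and its image are within distance $3\rho_{k+1}$ of a regular saddle of $f_{k+1}$. That saddle belongs to $\Sc_{k+1}$. So the image of the path is a $(k+1)$-route.
\end{proof}

\section{Proof of the main results}\label{s:main}

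\subsection{Counting the candidates}
We use the following consequence of the Lipton--Tarjan separator theorem, due to Frederickson \cite{Fr}; loops and parallel edges are handled by subdividing them. For $n_0\ge1$, the edges of a planar multigraph with $n$ edges can be partitioned into at most $C(1+n/n_0)$ \emph{pieces}, each with at most $n_0$ edges, so that the following holds. Summed over the pieces, the number of vertices shared with another piece is at most $Cn/\sqrt{n_0}$.

\begin{proposition}\label{p:rec}
For $k<J$ and large $R$,
\[
\E|\Sc_{k+1}|\le M^C\big(\eps^2s\,\E|\Sc_k|+R^2\eta_{k+1}^2s+1\big).
\]
\end{proposition}

\begin{proof}
Condition on $g_0,\dots,g_k$. Partition the edges of $G_k$ as above, before making the identifications, with $n_0=\eps^{-6}$. Regard each piece as a network whose terminals are its shared vertices and the terminals of $G_k$ that it contains. The total number of terminals of all the pieces is at most
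\begin{equation}\label{e:terminals}
C\big(\eps^3|\Sc_k|+B_k+1\big).
\end{equation}
By (C2), $\core_k$ is contained in the union of the cores of the pieces at width $3\eta'$.

\smallskip
\textbf{The noise on one piece.} The weights are $u(S)+\sigma g(S)$, where $\sigma=\sigma_{k+1}$ and $g=g_{k+1}$. Let $\mathbf K$ be the covariance matrix of $g$ on the edges of a piece.

Since no edge is crowded, the edges fall into groups of one or two, with distinct groups more than $L$ apart, and two edges of one group at least $s_0$ apart. Declare a group of two to be a twin if its distance is less than $s$. All other edges form classes by themselves. Let $\mathbf B$ be the matrix whose entry is $1$ when two edges are in the same class, and $0$ otherwise. We claim that
\begin{equation}\label{e:gram}
\mathbf K\ge\lambda\mathbf B,\qquad\lambda=cs^2 .
\end{equation}

By Lemma \ref{l:nondeg}(ii), the diagonal block of a group that is not a twin is at least $2\lambda I$, if $c$ is small. The block of a twin with correlation $\kappa$ is $\kappa\mathbf B+(1-\kappa)I$, where $\kappa\ge\frac12$ and $1-\kappa\ge cs_0^2$. So the block-diagonal part of $\mathbf K-\lambda\mathbf B$ is at least $c\eps^6I$. By (F1), the remaining part has norm at most $Cn_0L^{-1/2}=C\eps^7$. This proves \eqref{e:gram}.

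We may therefore write $g(S)=\sqrt\lambda\,Z_{[S]}+g'(S)$ on the piece, where the $Z_{[S]}$ are independent standard Gaussians indexed by the classes, and $g'$ is an independent centred Gaussian vector with variances at most $1$. Condition on $g'$. There are at most $R^3$ edges in total, so the event that $|g'(S)|>M$ for some $S$ contributes $o(1)$ to the expected size of the cores, even after summing over the pieces.

Off this event, divide the weights by $\sigma\sqrt\lambda$. Corollary \ref{c:twins} then applies with $\Lambda\le CM/s$, at the width $\bar\eps=3\eta'/(\sigma\sqrt\lambda)\le CM\eps/s$. Since $\eps^{c_0}=s^{10}$, we have
\[
(\Lambda\bar\eps)^{2+c_0}\le CM^6\eps^{2+c_0}s^{-6}\le CM^6\eps^2s .
\]
Sum over the pieces and take expectations. Using \eqref{e:terminals}, we obtain
\begin{equation}\label{e:sum}
\E|\core_k|\le M^C\Big(\eps^2s\,\E|\Sc_k|+\E B_k+1+\sum_{1\le2^j\le1/\bar\eps}4^{-j}\,\E\Pi_j\Big),
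\end{equation}
where $\Pi_j$ is the number of pairs of regular saddles of $u$ whose distance lies in $[s_0,s]$, and at both of which $|v|\le9\cdot2^j\eta'$.

\smallskip
\textbf{The twins.} On $\Ec_{k+1}$, the inverse function theorem gives a critical point of $v$ within distance $C\eta/\beta$ of each regular saddle $S$ of $u$. Its value is $v(S)+O(\eta^2/\beta)$, and distinct saddles give distinct points. So $\Pi_j$ is at most the number of pairs of critical points of $v$ with $|v|\le10\cdot2^j\eta'$ and distance in $[s_0/2,2s]$.

In the range of $j$ considered, $10\cdot2^j\eta'\le\eta\le s_0/2$. By Lemma \ref{l:KR}(i), and (F3) for the complement of $\Ec_{k+1}$,
\[
\E\Pi_j\le CM^4R^2\,4^j\eta_{k+1}^2s+1 .
\]
There are $O(M)$ values of $j$. Also $\E B_k\le CM^6R^2\eta_{k+1}^2s$ by \eqref{e:bad}. The proposition now follows from \eqref{e:cand} and \eqref{e:sum}.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}
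Put $y_k=\E|\Sc_k|/(R^2\eta_k^2)$. For $k\le J$ we have $R^2\eta_k^2\ge1/s$, with equality when $k=J$. So Proposition \ref{p:rec} gives
\[
y_{k+1}\le M^Cs\,(y_k+2),\qquad k<J .
\]
By the separation of regular saddles, $|\Sc_0|\le R^2/\eta_0$. Hence $y_0\le\eta_0^{-3}\le R^{6\theta}$, and $s^{J-1}y_0\le1$ by \eqref{e:scales}. Since $J$ is a constant, we conclude that $y_J\le M^Cs$. That is,
\[
\E|\Sc_J|\le M^C .
\]

Consider the last network $G_J$. Given $g_0,\dots,g_J$, each edge is undecided with probability at most $C\eta_{J+1}/\sigma_{J+1}\le CMs^{1/4}$. By \eqref{e:bad}, the set $Y$ is non-empty with probability at most $CM^6\eps^3/s$. So, outside an event of probability at most $M^Cs^{1/4}$, the event $\Ec_{J+1}$ holds and $Y^*$ is empty at stage $J$.

In this case, suppose that $\{f\le t\}\cap D$ contains a path from $A_1$ to $A_2$. By Lemmas \ref{l:push} and \ref{l:local}(i), its image under $\Phi_0$ is a $0$-route. Applying Lemma \ref{l:reroute} successively gives a $J$-route. One more application, in which $v=f$, gives a path from $A_1^1$ to $A_2^1$ in $\{f\le-2\eta_{J+1}\}\cap D^1$.

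Since $10t=\eta_{J+1}=R^{-1}s^{-1/4}$ and $s=R^{-\gamma c_0/10}$, the theorem holds with any $c<\gamma c_0/40$. \qed

\subsection{Proof of Theorems \ref{t:sphere} and \ref{t:plane}, and of Corollary \ref{c:sphere}}
Theorem \ref{t:sphere} is Theorem \ref{t:main} after rescaling the sphere and decreasing $c$.

Almost surely, the nodal set is a smooth curve that meets the sides of a given square transversally and avoids its corners. By duality, the symmetry $f\mapsto-f$ and invariance under a quarter turn, $\{f\le0\}$ crosses a square in a given direction with probability $\frac12$. On the sphere this applies to the image $Q_0$ of $[-\frac38,\frac38]^2$ under the exponential map.

By Theorem \ref{t:sphere}, outside an event of probability $o(1)$, a long crossing of $Q$ at level $\ell^{-1+c}$ yields a horizontal crossing of $Q_0$ at level $0$. Likewise, a vertical crossing of $Q_0$ at level $0$ yields a short crossing of $Q$ at level $-\ell^{-1+c}$. Corollary \ref{c:sphere} follows by monotonicity.

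In the plane, apply Theorem \ref{t:main} to $[0,2R]\times[0,R]$, which lies in a ball of radius $2R$. If $t\le(2R)^{-1+c}$, then, outside an event of probability $o(1)$ as $R\to\infty$, a left-right crossing at level $t$ yields one of $[1,2R-1]\times[-1,R+1]$ at level $0$. The latter has probability at most $\frac12$. So there is $R_0$ such that the probability in the definition of $\xi(t)$ is less than $\frac34$ whenever $R\ge R_0$ and $t\le(2R)^{-1+c}$.

The same is true for all $R\in[1,R_0]$ once $t$ is small. Indeed, if $t_i\to0$ and $R_i\to R$, crossings for infinitely many $i$ almost surely imply a crossing of $[0,2R]\times[0,R]$ at level $0$, and this has probability at most $\frac12$. Hence $\xi(t)\ge\frac12t^{-1/(1-c)}$ for small $t$, which proves Theorem \ref{t:plane}. \qed

\end{document}
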